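\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\n}{\mathbf n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Collapsing rings in the harmonic map heat flow]
{Existence and stability of collapsing rings for the three-dimensional
harmonic map heat flow into the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35B44, 58E20; Secondary 35K55}
\keywords{Harmonic map heat flow, type II blow-up, collapsing ring,
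Pohozaev identities, stability}

\begin{abstract}
We study the harmonic map heat flow
\[
u_t=\Delta u+|\nabla u|^2u,\qquad u:\Omega\times[0,T)\to S^2,
\]
where $\Omega$ is $\R^3$ or an axially symmetric bounded domain meeting its
axis. We construct solutions whose energy concentrates on a circle of radius
$\sqrt{2(T-t)}$ and which blow up at one point, when this circle disappears.
This settles a problem posed by D\'avila, del Pino, Pesce and Wei. The rings can
have any twist $k\ge0$, and their thickness is
$(T-t)^{\frac{m+1}2}|\log(T-t)|^{\gamma-1+o(1)}$, with $m\ge\max(k,1)$ any
integer and $\gamma=\gamma_{k,m}$ explicit. For $m=k\ge2$ the collapse is stable
under equivariant perturbations of the initial map.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with singularities of the harmonic map heat flow
\begin{equation}\label{P}\tag{P}
\begin{cases}
u_t=\Delta u+|\nabla u|^2u,\quad |u|=1&\text{in }\Omega\times(0,T),\\
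u=\n&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0&\text{in }\Omega,
\end{cases}
\end{equation}
where $\n=(0,0,1)\in S^2$. The set $\Omega$ is either $\R^3$, or a smooth bounded
domain of $\R^3$ which contains $0$ and is invariant under rotations about the
$x_3$-axis.

For planar domains, singularities are caused by the concentration of harmonic
spheres, or bubbles. Chang, Ding and Ye \cite{CDY} showed that this can happen in
finite time. Van den Berg, Hulshof and King \cite{BHK} predicted the bubble sizes
\begin{equation}\label{planar}
(T-t)^L|\log(T-t)|^{-\frac{2L}{2L-1}},\qquad L=1,2,\dots,
\end{equation}
and Rapha\"el and Schweyer \cite{RS1,RS2} constructed corotational solutions with
these sizes. D\'avila, del Pino and Wei \cite{DDW} obtained the rate $L=1$ without
symmetry.

In dimension three the flow is energy supercritical. Blow-up was established by
indirect arguments in \cite{CG,CD,Gr}. In particular, Chen and Ding \cite{CD}
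proved on closed manifolds that homotopically nontrivial data of small energy blow
up. For the target $S^3$ there are self-similar singularities \cite{Fan}; see
\cite{AKS} and its references for their stability. The general theory also allows
bubbles to concentrate along curves, which then move by curvature in a weak sense
\cite{LW}. For the target $S^2$, D\'avila, del Pino, Pesce and Wei \cite{DDPW}
constructed axially symmetric solutions of \eqref{P} which concentrate on a circle
of radius approximately $\sqrt{r_0^2+2(T-t)}$, with $r_0>0$. These solutions blow
up on the whole circle of radius $r_0$, at the planar rate $L=1$. At the end of the
introduction of \cite{DDPW}, the case $r_0=0$, in which the circle collapses to a
point of the axis, is proposed as an open problem.

Collapsing rings are known for the nonlinear Schr\"odinger equation \cite{MRS} and
for the Keller--Segel system \cite{CGMN}. The closest such result is that of del
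Pino, Lai, Musso, Wei and Zhou \cite{DLMWZ} on $u_t=\Delta u+u^3$ in dimensions
$5$, $6$ and $7$. We know of no earlier example for the harmonic map flow.

We solve the problem of \cite{DDPW} and determine the blow-up rate of the solutions
we construct. We also treat rings along which the bubble rotates, and show that two
or more turns make the collapse stable.

Some notation is needed for the statements. Regard $S^2$ as a subset of
$\C\times\R$ and let $k\ge0$ be an integer. A map is \emph{$k$-equivariant} if in
cylindrical coordinates it has the form
\[
(re^{i\vartheta},z)\longmapsto\bigl(e^{ik\vartheta}W(r,z),\,V(r,z)\bigr).
\]
We call $v=(W,V)$ its \emph{profile}; it is defined on the half-plane $\{r>0\}$.
The class considered in \cite{DDPW} is $k=0$. Let $\mathcal X_k$ be the set of
smooth $k$-equivariant maps $\Omega\to S^2$ which equal $\n$ outside a compact
subset of $\Omega$, with the topology of the $C^2$ norm. For $T>0$ and a point
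$x_*$ of the axis, put
\begin{equation}\label{sim}
s=-\log(T-t),\qquad U(y,s)=u\bigl(x_*+\sqrt{T-t}\,y,\,t\bigr),
\end{equation}
with $u$ extended by $\n$ outside $\Omega$. Let $v(s)$ be the profile of
$U(\cdot,s)$. The shrinking circle becomes $\Gamma=\{r=\sqrt2,\ z=0\}$. We use the
coordinate $\zeta=r-\sqrt2+iz$ and the discs $D_R=\{|\zeta|<R\}$. The bubbles are
\[
\Phi_{a,\xi}(\zeta)=\cS\Bigl(\frac a{\zeta-\xi}\Bigr),\qquad
\cS(w)=\Bigl(\frac{2w}{1+|w|^2},\frac{1-|w|^2}{1+|w|^2}\Bigr),
\qquad a\in\C\setminus\{0\},\ \xi\in\C .
\]
Finally, let
\[
\rho=\sqrt{e/2}\;re^{-(r^2+z^2)/4},\qquad
\cL f=\rho^{-1}\dv(\rho\nabla f)-k^2r^{-2}f .
\]
The operator $\cL$ is $\Delta_y-\frac12y\cdot\nabla_y$ acting on the functions
$e^{ik\vartheta}f$. Hence the eigenvalues of $-\cL$ in $L^2(\rho\,dr\,dz)$ are
$m/2$ with $m\ge k$ an integer, and the eigenfunctions are polynomials. For
$m\ge\max(k,1)$, choose a real orthonormal basis $\{f_j\}$ of the eigenspace of
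$m/2$ and set
\begin{equation}\label{gamma}
\gamma_{k,m}=\frac{16\pi}{m(2k^2-2m-3)}\sum_j|\nabla f_j(\sqrt2,0)|^2 .
\end{equation}

\begin{theorem}\label{th1}
Let $k\ge0$ and $m\ge\max(k,1)$ be integers, and let $x_*=0$. For every
sufficiently small $T>0$ there is $u_0\in\mathcal X_k$ such that the solution of
\eqref{P} has the following properties.
\begin{itemize}
\item[(i)] $u$ is smooth on $(\overline\Omega\times[0,T])\setminus\{(x_*,T)\}$.
\item[(ii)] There is a function $a(s)\in\C\setminus\{0\}$ such that, as
$s\to\infty$,
\[
\int_{D_1}|\nabla(v(s)-\Phi_{a(s),0})|^2\to0,\qquad
|\nabla U(\cdot,s)|^2dy\rightharpoonup8\pi\,\mathcal H^1|_\Gamma .
\]
\item[(iii)] The thickness $\mu(t)=\sqrt{T-t}\,|a(s)|$ satisfies, as $t\to T$,
\[
\mu(t)=(T-t)^{\frac{m+1}2}|\log(T-t)|^{\gamma_{k,m}-1+o(1)},\qquad
C^{-1}\le\mu(t)\|\nabla u(t)\|_{L^\infty}\le C .
\]
\end{itemize}
\end{theorem}

The blow-up is thus of type II. For $k=0$ and $m=1$ the eigenspace is spanned by
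$z$, and
\[
\mu(t)=(T-t)\,|\log(T-t)|^{-1-\frac25\sqrt{2\pi/e}+o(1)} .
\]
This is not one of the planar rates \eqref{planar}. For $m=k\ge1$ the eigenspace is
spanned by $r^k$, and
\[
\gamma_{k,k}=\frac{\sqrt{2\pi/e}}{2^{k-1}(k-1)!\,(2k^2-2k-3)} .
\]
The change of sign between $k=1$ and $k=2$ corresponds to a change of stability.

\begin{theorem}\label{th2}
Let $m=k\ge2$. There is a nonempty open set $\mathcal O\subset\mathcal X_k$ such
that, for every $u_0\in\mathcal O$, the solution of \eqref{P} satisfies
{\rm(i)--(iii)} for some $T>0$ and some point $x_*\in\Omega$ of the axis.
\end{theorem}

The initial maps in both theorems have Hopf invariant $\pm k$, and their energy can
be taken as small as we wish; see Appendix~\ref{appB}. So Theorem~\ref{th2}
identifies the singularity for an open set of equivariant data of the type
considered by Chen and Ding. We make no claim about perturbations which break the
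equivariance.

The difficulty of the case $r_0=0$ is that the radius of the ring is comparable to
the diffusion length $\sqrt{T-t}$. Its curvature then enters the equation for the
thickness at leading order, and the problem is not a perturbation of the planar
one. We do not use the gluing scheme of \cite{DDW,DDPW}, and we never invert the
linearized operator at a bubble. Instead, we define the center $\xi$ and the size
$a$ of the bubble as moments of the Jacobian of $v$, and derive their laws from
local identities of Pohozaev type. If $b$ is the leading Hermite coefficient of
$W$, the outcome is, in an integrated form,
\begin{equation}\label{formal}
\nu s\,(a'+\kappa a)\approx pb,\qquad b'+\nu b\approx8\pi pa,\qquad
\nu=\frac m2,\quad\kappa=\frac{k^2}2-\frac34,
\end{equation}
with a constant $p>0$. The main point of the derivation is that the dissipation
does not concentrate in the core of the ring (Lemma~\ref{core}).

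Several tools come from earlier work. Reading the center and the size of a bubble
from local Pohozaev identities, by pairing its singular tail with the regular part
of the solution, is an elliptic technique; see for instance \cite{GPY}. The
variables \eqref{sim} and the Gaussian energy go back to \cite{GK,St}. Moments of
the Jacobian appear in \cite{PT}. The antiholomorphic part of the gradient is used
as a small unknown in \cite{To,GKT}, and the choice of unstable parameters by a
topological argument is as in \cite{MZ}. We quote the rigidity estimate for maps of
degree one from \cite{BMS}.

Section~\ref{sec2} states the laws of the parameters and deduces both theorems from
them. These laws are proved in Section~\ref{sec3}. Appendix~\ref{appA} contains a
gradient estimate and the decomposition of a map near a bubble, and
Appendix~\ref{appB} contains the estimates for the initial data.

\section{Existence and stability of collapsing rings}\label{sec2}

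Fix $k$ and $m$, define $\nu$ and $\kappa$ by \eqref{formal}, and write
$\gamma=\gamma_{k,m}$. Note that $|\kappa-\nu|\ge\frac14$. We use the standard local
theory for \eqref{P}. Data in $\mathcal X_k$ have a unique smooth solution with
bounded gradient for a short time. It is $k$-equivariant, depends continuously on
the data, and continues as long as its gradient stays bounded. We always take
$|x_*|\le\frac12\operatorname{dist}(0,\partial\Omega)$ and put $s_0=-\log T$.

\subsection{The parameters and their laws}

Derivatives of profiles are taken in $(r,z)$, and integrals are with respect to
$dr\,dz$. We write $\partial=\frac12(\partial_r-i\partial_z)$, and $f(0)$ denotes
the value of $f$ at $\zeta=0$. The symbols $\|\cdot\|$ and
$\langle f,h\rangle=\int f\bar h\rho$ refer to $L^2(\rho)$. With $g=\log\rho$ we
have
\[
g(0)=0,\qquad\nabla g(0)=0,\qquad\nabla^2g(0)=\operatorname{diag}(-1,-\tfrac12).
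\]
In the rescaled domain, the profile $v=(W,V)$ solves
\begin{equation}\label{eq}
v_s=\Delta v+\nabla g\cdot\nabla v-k^2r^{-2}(W,0)+Ev,\qquad
E=|\nabla U|^2=|\nabla v|^2+k^2r^{-2}|W|^2 .
\end{equation}
Set
\[
J=v\cdot(v_r\times v_z),\qquad q=v_z-v\times v_r,\qquad\text{so that}\qquad
|\nabla v|^2=2J+|q|^2 .
\]
A bubble has $q=0$ and $\int J=4\pi$. Fix a radial $\chi\in C_c^\infty(D_{1/2})$
with $0\le\chi\le1$ and $\chi=1$ on $D_{1/4}$, and define
\begin{gather*}
G=\frac12\int(E-2\chi J)\rho
=\frac12\int\bigl(\chi|q|^2+(1-\chi)|\nabla v|^2+k^2r^{-2}|W|^2\bigr)\rho,\\
M=\int(1-V)\rho=\frac12\|v-\n\|^2,\qquad
\xi=\frac1{4\pi}\int\chi\zeta J,\qquad a=\frac1{4\pi}\int\chi\zeta WJ .
\end{gather*}

The functional $f\mapsto\bar\partial f(0)$ does not vanish on the $\nu$-eigenspace
of $-\cL$. Indeed, let $H_j$ be the Hermite polynomials of
$\partial_z^2-\frac z2\partial_z$. The eigenfunction $r^kH_{m-k}(z)$ has nonzero
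gradient at $\zeta=0$ unless $k=0$ and $m$ is even, and in that case
$(r^2-4)H_{m-2}(z)$ does. Hence there are $p>0$ and a complex eigenfunction $\psi$,
with $\|\psi\|=1$, such that
\begin{equation}\label{psi}
\bar\partial f(0)=p\langle f,\psi\rangle\qquad\text{whenever }-\cL f=\nu f .
\end{equation}
Here $p^2=\frac14\sum_j|\nabla f_j(0)|^2$. We put
\[
b=\langle W,\psi\rangle,\qquad \omega=\frac Wb-\psi=\omega_-+\omega_0+\omega_+,
\qquad\alpha=\frac{sa}b,\qquad\alpha_*=\frac p{\nu(\kappa-\nu)},
\]
where $\omega_-$, $\omega_0$, $\omega_+$ are the components of $\omega$ with
eigenvalues $<\nu$, $=\nu$, $>\nu$. By \eqref{gamma}, $\gamma=8\pi p\alpha_*$. In
particular $\gamma$ is nonzero and has the sign of $\kappa-\nu$.

Let $\ve_0\in(0,\frac12)$ be the constant of Lemma~\ref{reg}. If $|v-\n|\le\ve_0$
outside $D_{1/4}$, then $v=\cS(w)$ there with $|w|<1$. Replacing $w$ by
$\chi(\zeta/2)w$ gives a map $\tilde v:\C\to S^2$ which equals $v$ on $D_{1/2}$ and
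$\n$ outside $D_1$. Its degree is $\frac1{4\pi}\int J(\tilde v)$.

Fix a constant $K>0$, to be chosen in Lemma~\ref{step}, and let $N=2|\gamma|+1$. We
call a solution \emph{admissible} on $[s_0,s_1]$ if at the time $s_0$
\begin{equation}\label{H0}
|U-\n|+|\nabla U|+|\nabla^2U|\le\frac{\ve_0}2\ \text{ for }|\zeta|\ge\frac18,
\qquad\frac12\le e^{\nu s_0}|b|\le2,
\end{equation}
and if on $[s_0,s_1]$ it is smooth and satisfies
\begin{gather}
|v-\n|\le\ve_0\ \text{ outside }D_{1/4},\qquad\deg\tilde v=1,\label{H1}\\
s^{-N}\le e^{\nu s}|b|\le s^N,\qquad G+M\le K|b|^2,\label{H2}\\
|\alpha-\alpha_*|\le\tfrac12|\alpha_*|,\qquad|\xi|\le e^{-3\nu s/2}.\label{H3}
\end{gather}
From now on, $C$ and $O(\cdot)$ may depend on $\Omega$, $k$, $m$ and $K$, while
$C_0,C_1,\dots$ do not depend on $K$. The symbol $o(1)$ denotes a quantity which
tends to $0$ as $s\to\infty$, uniformly over all admissible solutions.

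\begin{proposition}\label{laws}
Let $s_0$ be large, depending on $K$. A solution which is admissible on $[s_0,s_1]$
has the following properties on this interval.

{\rm(a)} $|v-\n|\le\ve_0/2$ outside $D_{1/4}$, and
\begin{gather*}
\|\nabla(v-\Phi_{a,0})\|_{L^2(D_1)}=o(1),\qquad M\le\|W\|^2+o(|b|^2),\\
\|\nabla U(\cdot,s)\|_{L^\infty}\le C|a(s)|^{-1}+C(s-s_0)^{-1/2}.
\end{gather*}

{\rm(b)} The components with eigenvalue $\nu$ satisfy
\begin{equation}\label{blaw}
\frac{b'}b=-\nu+\frac{8\pi p\alpha+o(1)}s,\qquad
\omega_0'=-\frac{8\pi p\alpha}s\,\omega_0+\frac{o(1)}s .
\end{equation}

{\rm(c)} The energies satisfy
\begin{equation}\label{energy}
G'+\tfrac12\|v_s\|^2\le C_0(G+M),\qquad M'+\tfrac12G\le C_0M+o(1)\|v_s\|^2 .
\end{equation}

{\rm(d)} If $0\le\sigma\le1$ and $[s,s+\sigma]\subset[s_0,s_1]$, then
\begin{align}
\xi(s+\sigma)&=e^\sigma\re\xi(s)+ie^{\sigma/2}\im\xi(s)+O(|b(s)|^2),\label{xilaw}\\
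\omega(s+\sigma)&=e^{\sigma(\cL+\nu)}\omega(s)+o(1)\quad\text{in }L^2(\rho),
\label{omlaw}\\
\alpha(s+\sigma)-\alpha_*&=e^{(\nu-\kappa)\sigma}(\alpha(s)-\alpha_*)
+O(\|\omega(s)\|^{1/2})+o(1).\label{alaw}
\end{align}
\end{proposition}

The proof is given in Section~\ref{sec3}.

\subsection{The finite dimensional problem}

For a small $\delta>0$, define
\[
Z^1=\frac{e^{3\nu s/2}\xi}\delta,\quad Z^2=\frac{\alpha-\alpha_*}\delta,\quad
Z^3=\frac{\omega_-}{\delta^4},\quad Z^4=\frac{\omega_0}{\delta^4},\quad
Z^5=\frac{\omega_+}{\delta^4}.
\]
We regard each $Z^i$ as an element of a real Hilbert space, with product $\cdot$
and norm $|\cdot|$. The space of $Z^4$ is the complex orthogonal complement of
$\psi$ in the $\nu$-eigenspace. Only the space of $Z^5$ has infinite dimension, and
those of $Z^3$ and $Z^4$ may be zero. The set of unstable indices is
\[
\cU=\{1,3\}\ \text{ if }\kappa>\nu,\qquad\cU=\{1,2,3,4\}\ \text{ if }\kappa<\nu .
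\]

\begin{lemma}\label{step}
For each large $K_0$ there are $K>K_0$ and $\delta_0>0$ such that the following
holds if $0<\delta\le\delta_0$ and $s_0$ is large, depending on $K_0$ and $\delta$.
Suppose that a solution is admissible on $[s_0,s]$, and that $G\le K_0|b|^2$ and
$\max_i|Z^i|\le1$ at the time $s$. Then it is admissible on $[s_0,s+1]$, and
\begin{gather}
G(s+1)\le K_0|b(s+1)|^2,\qquad|Z^i(s+1)|\le1\quad\text{for }i\notin\cU,\label{in}\\
Z^i(s+1)\cdot Z^i(s)>1\quad\text{if }i\in\cU\text{ and }|Z^i(s)|=1.\label{out}
\end{gather}
\end{lemma}

\begin{proof}
Let $\bar s\le s+1$ be the supremum of the times up to which the solution is
admissible. By the gradient bound in Proposition~\ref{laws}(a), the solution
continues beyond $\bar s$, and it is admissible on $[s_0,\bar s]$. We show that the
inequalities in \eqref{H1}--\eqref{H3} are strict at $\bar s$. This forces
$\bar s=s+1$.

For \eqref{H1} this is part of (a). By \eqref{blaw} and \eqref{H3},
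$|\frac d{ds}\log(e^{\nu s}|b|)|\le2|\gamma|/s$. Together with \eqref{H0}, this
improves the bounds on $b$ in \eqref{H2}. It also gives
$|b|\ge\frac12e^{-\nu}|b(s)|$ on $[s,\bar s]$. By (a), $M(s)\le2|b(s)|^2$. Adding
the two inequalities \eqref{energy} and using Gronwall's lemma, we find
\begin{equation}\label{gron}
(G+M)(\bar s)+\int_s^{\bar s}\|v_s\|^2\le C_1(K_0+2)|b(\bar s)|^2
\end{equation}
with $C_1\ge1$. We take $K=2C_1(K_0+2)$. Finally, \eqref{xilaw} and \eqref{alaw}
give $|Z^1|+|Z^2|\le C$ on $[s,\bar s]$, which improves \eqref{H3} when $\delta$ is
small. Thus $\bar s=s+1$.

The second inequality of \eqref{energy} and \eqref{gron} show that
$\sup M+\int G\le C_2|b(s)|^2$ on $[s,s+1]$, with $C_2$ independent of $K_0$.
Integrate the first inequality from a time at which $G$ is at most its mean. This
gives $G(s+1)\le C_3|b(s+1)|^2$, with $C_3$ independent of $K_0$. We require
$K_0\ge C_3$.

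Since $\|\omega(s)\|^{1/2}\le2\delta^2$, parts (b) and (d) give
\[
Z^i(s+1)=A_iZ^i(s)+O(\delta)\quad(i\ne4),\qquad
Z^4(s+1)=\Bigl(1-\frac\gamma s\Bigr)Z^4(s)+O\Bigl(\frac\delta s\Bigr).
\]
The operators $A_i$ are symmetric, with $A_1,A_3\ge e^{1/2}$, $A_2=e^{\nu-\kappa}$
and $0\le A_5\le e^{-1/2}$. As $\gamma$ has the sign of $\kappa-\nu$, the remaining
assertions follow for small $\delta$.
\end{proof}

We next choose the initial data. Let $s_*$ be large and $\beta=e^{-\nu s_*}$. The
parameter is $\mathbf t=(t^i)_{i\in\cU}$, where $t^i$ lies in the space of $Z^i$ and
$|\mathbf t|:=\max|t^i|\le2$. We set $t^i=0$ for $i\notin\cU$. Let $U_0$ be the
$k$-equivariant map with profile $\cS(w_0)$, where
\[
w_0=\frac{\beta(\alpha_*+\delta t^2)}{s_*}\,\frac{\chi(\zeta)}\zeta
+\frac\beta2\,\chi\Bigl(\frac{|y|}{s_*}\Bigr)\bigl(\psi+\delta^4t^3+\delta^4t^4\bigr).
\]
We move the pole of $w_0$ to $\xi_0=\delta\beta^{3/2}t^1$ by prescribing
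\begin{equation}\label{data}
U(y,s_0)=U_0\bigl(\Lambda(y-(0,0,\im\xi_0))\bigr),\qquad
\Lambda=\frac{\sqrt2}{\sqrt2+\re\xi_0}.
\end{equation}
We allow $x_*$ and $s_0$ to depend continuously on $\mathbf t$, provided that
$|s_0-s_*|\le\beta$. By Lemma~\ref{initial}, if $K_0$ is large, $\delta$ is small and
then $s_*$ is large, the inequalities in \eqref{H0}--\eqref{H3} are strict at $s_0$,
the degree is one, and
\begin{equation}\label{start}
G(s_0)<K_0|b(s_0)|^2,\qquad|Z^i(s_0)-t^i|<\tfrac12\quad(1\le i\le5).
\end{equation}

\begin{proposition}\label{shoot}
Every continuous family of data with these properties contains one whose solution
is admissible on $[s_0,\infty)$. This solution satisfies {\rm(i)--(iii)} of
Theorem~\ref{th1}.
\end{proposition}

\begin{proof}
{\bf Step 1.} Put $P_n(\mathbf t)=(Z^i(s_0+n))_{i\in\cU}$ and
\[
O_0=\{|\mathbf t|<2\},\qquad O_{n+1}=\{\mathbf t\in O_n:|P_n(\mathbf t)|<1\}.
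\]
We prove three statements by induction. First, for $\mathbf t\in\overline{O_n}$ the
solution is admissible on $[s_0,s_0+n]$, and at the final time $G\le K_0|b|^2$ and
$|Z^i|\le1$ for $i\notin\cU$. Second, $|P_n|>1$ on $\partial O_n$. Third,
$\deg(P_n,O_n,0)=1$.

For $n=0$ they follow from \eqref{start}. Suppose that they hold for $n$. Then
$\overline{O_{n+1}}\subset O_n$ and $|P_n|=1$ on $\partial O_{n+1}$, and
$\deg(P_n,O_{n+1},0)=1$ by excision. Lemma~\ref{step} applies on
$\overline{O_{n+1}}$ and gives the first statement. By \eqref{out}, on
$\partial O_{n+1}$ we have $|P_{n+1}|>1$, and the segment from $P_n$ to $P_{n+1}$
avoids $0$. This gives the other two.

The sets $\overline{O_n}$ are therefore nonempty, compact and nested. We choose
$\mathbf t$ in their intersection.

{\bf Step 2.} The functions $\omega$ and $\alpha$ are bounded. A bounded sequence
with $x_{n+1}=Ax_n+o(1)$ tends to zero if $\|A\|<1$ or $\|A^{-1}\|<1$. So
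\eqref{omlaw} gives $\omega_\pm\to0$. By \eqref{H3}, $\re(8\pi p\alpha)$ has a fixed
sign and modulus at least $|\gamma|/2$. The same argument, applied to \eqref{blaw}
in the variable $\log s$, gives $\omega_0\to0$. Then \eqref{alaw} gives
$\alpha\to\alpha_*$. Integrating the equation for $b$, we obtain
\[
|b|=e^{-\nu s}s^{\gamma+o(1)},\qquad|a|=e^{-\nu s}s^{\gamma-1+o(1)} .
\]
Now (ii) follows from Proposition~\ref{laws}(a) and $G\to0$. The upper gradient
bound in (iii) is contained in (a). The lower one holds because
$\int_{D_{|a|}}|\nabla v|^2\to4\pi$.

If $x\ne x_*$, then \eqref{H1} gives $|u-\n|\le\ve_0$ near $x$ for all $t$ close to
$T$. Lemma~\ref{reg} bounds $\nabla u$ there, and (i) follows from parabolic
regularity.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{th1}]
Apply Proposition~\ref{shoot} to \eqref{data} with $x_*=0$ and $s_0=s_*=-\log T$.
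\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
If $m=k\ge2$, then $\kappa>\nu$ and $\nu$ is the lowest eigenvalue. So
$\mathbf t=t^1$, and $U_0$ does not depend on $\mathbf t$. Let
$\bar u_0(x)=U_0(e^{s_*/2}x)$, and choose
\[
T=\Lambda^2e^{-s_*},\qquad x_*=-\sqrt T\,(0,0,\im\xi_0).
\]
Then \eqref{data} is the single map $\bar u_0$, written in the variables \eqref{sim}
of a two-parameter family of points $(x_*,T)$. The hypotheses of
Proposition~\ref{shoot} are open conditions, and $\mathbf t$ ranges over a compact
set. Hence they remain true for every $u_0\in\mathcal X_k$ close enough to
$\bar u_0$. The proposition selects a pair $(x_*,T)$ for each such $u_0$.
\end{proof}

\section{The laws for the center and the size}\label{sec3}

This section proves Proposition~\ref{laws}. For $x\in\R^3$ we write
$[x]=x_1+ix_2$, so that $W=[v]$.

\subsection{Pohozaev type identities}

We have $v_r\times v_z=Jv$ and $v\times q=v\times v_z+v_r$. Differentiating $q$ and
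$v\times q$, we get
\begin{equation}\label{tau}
\tau:=\Delta v+|\nabla v|^2v=\partial_zq+\partial_r(v\times q)+|q|^2v .
\end{equation}
Since $v_r$, $v_z$ and $v_s$ lie in a plane,
$\partial_sJ=\partial_r\bigl(v\cdot(v_s\times v_z)\bigr)
+\partial_z\bigl(v\cdot(v_r\times v_s)\bigr)$. In terms of $q$,
\begin{equation}\label{jac}
\partial_sJ=\dv(v_s\cdot\nabla v+\cR),\qquad
\cR=-\bigl(v_s\cdot(v\times q),\ v_s\cdot q\bigr),\qquad|\cR|\le|v_s||q| .
\end{equation}
Multiplying \eqref{eq} by $\partial_iv$ and summing over $j$ gives
\begin{equation}\label{poh}
v_s\cdot\partial_iv=\partial_j\Sigma_{ij}+\Sigma_{ij}\partial_jg
+\tfrac12|\nabla v|^2\partial_ig-\tfrac12k^2r^{-2}\partial_i|W|^2,
\end{equation}
where $\Sigma_{ij}=\partial_iv\cdot\partial_jv-\frac12\delta_{ij}|\nabla v|^2$
satisfies $|\Sigma|\le C_0|q||\nabla v|$.

\begin{lemma}\label{boch}
If $\|q\|_{L^2(D_1)}$ is small, then every Lipschitz function $\eta$ with compact
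support in $D_1$ satisfies
\[
\int\bigl|\nabla|\eta q|\bigr|^2+\int|\eta q|^2|\nabla v|^2\le
C_0\int\eta^2\bigl(|v_s|^2+|\zeta|^2|\nabla v|^2+|W|^2\bigr)
+C_0\int|\nabla\eta|^2|q|^2 .
\]
\end{lemma}

\begin{proof}
Let $\nabla^v$ be the covariant derivative on tangent fields along $v$. It commutes
with $v\times{}$, and
$(\nabla^v_z\nabla^v_r-\nabla^v_r\nabla^v_z)f=J\,v\times f$. For a compactly
supported tangent field $f$, integration by parts therefore gives
\[
\int|\nabla^v_zf+v\times\nabla^v_rf|^2=\int|\nabla^vf|^2+\int J|f|^2 .
\]
By \eqref{tau}, $\tau=\nabla^v_zq+v\times\nabla^v_rq$. Taking $f=\eta q$, we obtain
\[
\int|\nabla^vf|^2+\frac12\int|f|^2|\nabla v|^2\le
2\int\eta^2|\tau|^2+2\int|\nabla\eta|^2|q|^2+\frac12\int\eta^2|q|^4 .
\]
We have $\nabla(\eta|q|^2)=2q\cdot\nabla^vf-|q|^2\nabla\eta$. By the embedding of
$W^{1,1}$ in $L^2$, the last integral is at most
$C_0\|q\|_{L^2(D_1)}^2\int(|\nabla^vf|^2+|\nabla\eta|^2|q|^2)$, so it can be
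absorbed. It remains to use $|\nabla|f||\le|\nabla^vf|$ and the bound
$|\tau|\le|v_s|+C_0|\zeta||\nabla v|+C_0|W|$, which follows from \eqref{eq}.
\end{proof}

\subsection{Admissible solutions}

Consider an admissible solution and put $\ve^2=G+M$. Since $2M\ge|b|^2$, the numbers
$\ve$ and $|b|$ are comparable. Also $|a|$ is comparable to $|b|/s$, so
$|a|\ge\ve^{3/2}$. At each time, Lemma~\ref{dec} gives a rotation $Q$ and a bubble
$\Phi=\Phi_{\hat a,\hat\xi}$ such that, with $\lambda=|\hat a|$,
\begin{equation}\label{split}
\begin{gathered}
v=\n+Q(\Phi-\n)+\phi\ \text{ in }D_1,\qquad\|\phi\|_{H^1(D_1)}\le C_0\ve,\\
Q=I+o(1),\qquad\hat a=(1+o(1))a,\qquad\hat\xi=o(\lambda).
\end{gathered}
\end{equation}
We never differentiate this decomposition in time. From
\begin{equation}\label{bubble}
|\Phi-\n|^2=\frac{4\lambda^2}{|\zeta-\hat\xi|^2+\lambda^2},\qquad
|\nabla\Phi|^2=\frac{8\lambda^2}{(|\zeta-\hat\xi|^2+\lambda^2)^2}
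\end{equation}
and $\log(1/\lambda)=(1+o(1))\nu s$, we get
\begin{equation}\label{tail}
\int_{D_1}\bigl(|\Phi-\n|^2+|\zeta|^2|\nabla\Phi|^2\bigr)\le C\lambda^2s=o(|b|^2).
\end{equation}
Consequently,
\begin{equation}\label{basic}
\int_{D_1}\bigl(|q|^2+|\zeta|^2|\nabla v|^2+|v-\n|^2\bigr)\le C_0\ve^2 .
\end{equation}
Lemma~\ref{boch} with $\eta=\chi(\zeta/2)$ now gives
\begin{equation}\label{qH1}
\|q\|_{L^6(D_{1/2})}^2+\bigl\||q|\bigr\|_{H^1(D_{1/2})}^2\le C_0\cD,\qquad
\cD:=\|v_s\|^2+\ve^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{laws}{\rm(a), (b)}]
The estimate for $\nabla(v-\Phi_{a,0})$ follows from \eqref{split}. Next,
$2M=\|W\|^2+\|1-V\|^2$. Outside $D_{1/4}$ we have $1-V\le|W|$. Inside,
$(1-V)^2=\frac14|v-\n|^4\le C(|\Phi-\n|^2+|\phi|^4)$. Hence
$M\le\|W\|^2+o(|b|^2)$.

We apply Lemma~\ref{reg} with $R=c\sqrt{T-t}$ and $c>0$ small. At a point with
$|\zeta|\ge\frac12$, its first alternative holds by \eqref{H1}. At a point with
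$\frac14\le|\zeta|\le\frac12$, the cylinder stays in $\{\frac18<|\zeta|<1\}$. For a
small ball $B_\varrho\subset\R^3$ contained in $\{|\zeta|<1\}$, the quantity
$\varrho^{-1}\int_{B_\varrho}|\nabla U|^2dy$ is at most a constant times the
integral of $E$ over the corresponding disc of radius $\varrho$. So the second
alternative holds by \eqref{basic}. The condition on $u_0$ follows from \eqref{H0}.
We conclude that
\begin{equation}\label{outer}
|\nabla U|\le C\qquad\text{for }|\zeta|\ge\tfrac14 .
\end{equation}
With \eqref{basic}, this gives $|v-\n|\le C\ve^{1/2}$ on $\partial D_{1/4}$. In the
region $|\zeta|>\frac14$, the bounded function $|u-\n|^2=2(1-u_3)$ is a subsolution
of the heat equation, because $u_3>0$. The maximum principle and \eqref{H0} give
$|v-\n|\le\ve_0/2$ there.

Integrals with the weight $\rho$ are Gaussian integrals in $\R^3$, so integration by
parts produces no term on the axis. The rescaled boundary of $\Omega$ lies in
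$\{|y|\ge ce^{s/2}\}$, and $U_s=-\frac12y\cdot\nabla U$ on it. By \eqref{outer}, all
boundary terms below are $O(e^{-s^2})$.

Let $-\cL f=\nu_ff$. Since $W_s=\cL W+EW$, we need to compute $\int EW\bar f\rho$.
Splitting at $|y|=s$ and using \eqref{outer}, we find
\[
\Bigl|\int(E-2\chi J)W\bar f\rho\Bigr|\le s^{C_f}G+C_fe^{-s^2/8}=o(|a|).
\]
In the remaining term $2\int\chi JW\bar f\rho$, expand $\bar f\rho$ to first order
at $\zeta=0$. The remainder contributes $O(\ve^2)$ by \eqref{basic}. The constant
term and the term in $\bar\zeta$ contribute $o(|a|)$ by \eqref{moments}. Therefore
\begin{equation}\label{mode}
\frac d{ds}\langle W,f\rangle=-\nu_f\langle W,f\rangle
+8\pi\,\overline{\bar\partial f(0)}\,a+o(|a|).
\end{equation}
By \eqref{psi}, $\bar\partial\psi(0)=p$, and $\bar\partial f(0)=0$ if $\nu_f=\nu$ and
$f\perp\psi$. This proves (b). In particular, $|b|$ and $|a|$ change by bounded
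factors on time intervals of length one.

Finally, by \eqref{split} the integral of $E$ over a disc of radius $\varrho$ in
$D_1$ is at most $C\varrho^2|a|^{-2}+C\ve^2$. So the second alternative of
Lemma~\ref{reg} holds at points with $|\zeta|\le\frac14$, for
$R=c\sqrt{T-t}\,\min\{|a|,(s-s_0)^{1/2}\}$. This cylinder does not meet $\{t=0\}$,
and the gradient bound in (a) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{laws}{\rm(c)} and of \eqref{xilaw}]
Up to a boundary term, $\frac12\frac d{ds}\int E\rho=-\|v_s\|^2$. Since
$|\nabla(\chi\rho)|\le C_0|\zeta|$, the relations \eqref{jac} and \eqref{basic} give
$|\frac d{ds}\int\chi\rho J|\le C_0\ve\|v_s\|$. The first inequality of
\eqref{energy} follows. It implies
\begin{equation}\label{diss}
\int_s^{s+\sigma}\cD\le C|b(s)|^2\qquad(0\le\sigma\le1).
\end{equation}

Again up to a boundary term,
\[
M'=-\int EV\rho=-\int(E-2\chi J)V\rho-2\int\chi\rho JV .
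\]
The function $JV$ is the Jacobian determinant of $W$. After an integration by parts,
the last term is at most
\[
C_0\int_{D_1}|\zeta||W||\nabla v|\le C_1M^{1/2}\ve\le\tfrac12G+C_2M .
\]
The set $\{V<\frac12\}$ lies in $D_{1/4}$ and has area at most $C_0M$. On it,
$E-2\chi J=|q|^2+k^2r^{-2}|W|^2$. By \eqref{qH1},
\[
\int(E-2\chi J)V\rho\ge G-C_0M-C_0M^{1/2}\cD .
\]
This proves the second inequality of \eqref{energy}.

Write $\zeta=\zeta_1+i\zeta_2$ and $\xi=\xi_1+i\xi_2$, and let $c_1=1$,
$c_2=\frac12$. The function $h=\chi\zeta_i$ satisfies
$-\nabla h\cdot\nabla g=c_ih+O(|\zeta|^2)$, and $\nabla^2h=0$ on $D_{1/4}$. Test
\eqref{jac} with $h$, insert \eqref{poh}, and use \eqref{basic}. We obtain
\[
4\pi\xi_i'=-\int(\nabla h\cdot\nabla g)J+O(\ve^2+\ve\|v_s\|)
=4\pi c_i\xi_i+O(\cD).
\]
With \eqref{diss}, this gives \eqref{xilaw}.
\end{proof}

\subsection{The size of the bubble}

Fix an interval $[s,s+\sigma]$ as in (d). Put
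\[
b_*=b(s),\qquad\ell=|b_*|/s,\qquad d=(|\zeta|^2+\ell^2)^{1/2}.
\]
On this interval $\lambda$ is comparable to $\ell$, and $|\nabla\Phi|$ is comparable
to $\ell d^{-2}$. The core of the ring enters the equation for $a$ through the
following integral.

\begin{lemma}\label{core}
We have $\displaystyle\int_s^{s+\sigma}\!\!\int_{D_{1/2}}|q|\,\ell^2d^{-4}=o(|b_*|)$.
\end{lemma}

\begin{proof}
Fix $\theta\in(0,\frac14)$. Since $\int_0^\theta\frac{dt}{t|\log t|}=\infty$, there
is a Lipschitz function $0\le\eta\le1$, supported in $D_\theta$ and equal to $1$
near $0$, with
\[
|\nabla\eta|\le\frac{\theta}{|\zeta|\,\bigl|\log|\zeta|\bigr|}.
\]
Hardy's inequality
$\int_{D_{1/2}}f^2|\zeta|^{-2}(\log|\zeta|)^{-2}\le C\|f\|_{H^1(D_{1/2})}^2$ and
\eqref{qH1} give $\int|\nabla\eta|^2|q|^2\le C\theta^2\cD$. Using also \eqref{tail}
and the $L^4$ bounds on $q$ and $\phi$, we find for large $s$ that
\begin{equation}\label{small}
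\int|\nabla\eta|^2|q|^2+\int\eta^2\bigl(|q|^2+|\zeta|^2|\nabla v|^2+|W|^2\bigr)
\le C\theta\cD .
\end{equation}
Here and below, $C$ is independent of $\theta$.

Let $G_\eta=\frac12\int\eta^2(E-2J)\rho$ and $I_\eta=\int\eta^2|v_s|^2\rho$. By
\eqref{small}, $0\le G_\eta\le C\theta\cD$. When we differentiate $G_\eta$ by means
of \eqref{eq} and \eqref{jac}, the two terms containing
$\nabla\eta^2\cdot(v_s\cdot\nabla v)$ cancel. What remains is
\[
G_\eta'=-I_\eta+\int\rho\,\nabla\eta^2\cdot\cR
+\int\eta^2\nabla\rho\cdot(v_s\cdot\nabla v+\cR)\le-\tfrac12I_\eta+C\theta\cD .
\]
Multiply this inequality at the time $s+\sigma'$ by $\min(1,\sigma'/\sqrt\theta)$
and integrate. By \eqref{diss}, the integral of $I_\eta$ over
$\{\sigma'\ge\sqrt\theta\}$ is at most $C\sqrt\theta\,|b_*|^2$. On
$\{\sigma'\le\sqrt\theta\}$ we use $I_\eta\le\cD$. The Cauchy--Schwarz inequality on
both sets gives
\begin{equation}\label{Ieta}
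\int_s^{s+\sigma}I_\eta^{1/2}\le C\theta^{1/4}|b_*| .
\end{equation}

Let $f=\eta|q|$. The Poincar\'e inequality on $S^2$, pulled back by the conformal
map $\Phi$, and the bound $|\nabla\Phi|\le|\nabla v|+|\nabla\phi|$ give
\begin{align*}
\|f\nabla\Phi\|_{L^2}&\le C\|\nabla f\|_{L^2}+C\int f|\nabla\Phi|^2\\
&\le C\|\nabla f\|_{L^2}+C\|f\nabla v\|_{L^2}+C\ve\|f\nabla\Phi\|_{L^2}.
\end{align*}
We absorb the last term and apply Lemma~\ref{boch} and \eqref{small}:
\[
\int\eta|q|\,\ell^2d^{-4}\le C\|f\nabla\Phi\|_{L^2}\le C(I_\eta+\theta\cD)^{1/2}.
\]
Moreover, $\int_{D_{1/2}}(1-\eta)|q|\ell^2d^{-4}\le C_\theta\ell^2\ve$. By
\eqref{Ieta} and \eqref{diss}, the integral in the lemma is at most
$(C\theta^{1/4}+o(1))|b_*|$. As $\theta$ is arbitrary, the lemma follows.
\end{proof}

We now test the equation with a regularization of $1/\bar\zeta$. Let
\[
Y=\frac{\chi\zeta}{d^2},\qquad\widehat Y=\dv(Y\nabla g)+\frac{k^2}{r^2}Y,\qquad
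\widetilde Y=4\,\bar\partial\Bigl(\frac{\zeta\,\partial\chi}{d^2}\Bigr).
\]

\begin{lemma}\label{size}
On $[s,s+\sigma]$ we have
\begin{equation}\label{WY}
\frac d{ds}\int WY=\int W(\widetilde Y-\widehat Y)+\mathcal E,\qquad
\int_s^{s+\sigma}|\mathcal E|=o(|b_*|),
\end{equation}
and
\begin{equation}\label{pair}
\begin{aligned}
\int WY&=4\pi\nu sa+\int[\phi]Y+o(|b_*|),\\
\int W\widehat Y&=4\pi\kappa\nu sa+\int[\phi]\widehat Y+o(|b_*|).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq} and \eqref{tau},
\[
W_s=\partial_z[q]+\partial_r[v\times q]+\nabla g\cdot\nabla W-k^2r^{-2}W
+\bigl(|q|^2+k^2r^{-2}|W|^2\bigr)W .
\]
We have $[v\times q]=iV[q]-iq_3W$ and $q_3=q\cdot(\n-v)$. Hence
$[v\times q]=i[q]+O(|q||v-\n|^2)$. Since $|Y|\le d^{-1}$ and
$|\nabla Y|\le Cd^{-2}$, we get
\[
\frac d{ds}\int WY=-2i\int[q]\,\partial Y-\int W\widehat Y
+O\Bigl(\int_{D_{1/2}}\frac{|q||v-\n|^2}{d^2}+\frac{|q|^2+|W|^3}d\Bigr).
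\]
We use $|v-\n|\le C\ell d^{-1}+|\phi|$, the $L^6$ bounds on $q$ and $\phi$, and the
estimates $\|d^{-2}\|_{L^2}\le C/\ell$ and $\|d^{-1}\|_{L^2(D_1)}\le C\sqrt s$. They
bound the error term by
\[
C\int_{D_{1/2}}|q|\,\ell^2d^{-4}
+C\bigl(s|b_*|\cD^{1/2}+\sqrt s\,\cD+\ell+\sqrt s\,|b_*|^3\bigr).
\]
Its time integral is $o(|b_*|)$ by Lemma~\ref{core} and \eqref{diss}.

Next, $\partial Y=\chi\ell^2d^{-4}+\zeta d^{-2}\partial\chi$. The first summand is
again covered by Lemma~\ref{core}. The second is supported in
$D_{1/2}\setminus D_{1/4}$, and $[q]=-2i\bar\partial W+O(|v-\n||\nabla v|)$. By
\eqref{basic}, it contributes $\int W\widetilde Y+O(\ve^2)$. This proves \eqref{WY}.

For \eqref{pair}, note that $|Y|+|\widehat Y|\le Cd^{-1}$ and
$[Q(\Phi-\n)]=[\Phi]+o(\ell d^{-1})$. For $\ell\le|\zeta|\le\frac14$, the expansion
$g_r-ig_z=-\frac34\bar\zeta-\frac14\zeta+O(|\zeta|^2)$ and the definitions give
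\begin{gather*}
[\Phi]=\frac{2\hat a}\zeta+O\Bigl(\frac{\ell^2}{|\zeta|^2}\Bigr),\qquad
Y=\frac1{\bar\zeta}+O\Bigl(\frac{\ell^2}{|\zeta|^3}\Bigr),\\
\widehat Y=\frac\kappa{\bar\zeta}+\frac\zeta{4\bar\zeta^2}
+O\Bigl(1+\frac{\ell^2}{|\zeta|^3}\Bigr).
\end{gather*}
The function $\bar\zeta^{-2}$ has mean zero on circles. Therefore
\[
\int[\Phi]Y=4\pi\hat a\log\frac1\ell+O(\ell),\qquad
\int[\Phi]\widehat Y=4\pi\kappa\hat a\log\frac1\ell+O(\ell).
\]
Since $\log(1/\ell)=(1+o(1))\nu s$ and $\ell s=|b_*|$, we obtain \eqref{pair}.
\end{proof}

\begin{proof}[Proof of \eqref{omlaw} and \eqref{alaw}]
Take any sequence of admissible solutions and intervals $[s_n,s_n+\sigma_n]$ with
$s_n\to\infty$. It suffices to prove both estimates along a subsequence, with a
constant in \eqref{alaw} which does not depend on the sequence. Let $b_n=b(s_n)$,
and for $0\le\sigma\le\sigma_n$ put
\[
F_n(\sigma)=\frac{W(s_n+\sigma)}{b_n},\qquad
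a_n(\sigma)=\frac{s_n\,a(s_n+\sigma)}{b_n}.
\]

{\bf Step 1.} Let $\mathcal H$ be the form domain of $\cL$. It is compactly embedded
in $L^2(\rho)$. By \eqref{split}, the functions
$F_n(\sigma)-\chi[Q(\Phi-\n)]/b_n$ have norm at most $C$ in $\mathcal H$. By
\eqref{tail}, they differ from $F_n(\sigma)$ by $o(1)$ in $L^2(\rho)$. So all the
$F_n(\sigma)$ lie within $o(1)$ of a fixed compact subset of $L^2(\rho)$.

Along a subsequence, $F_n|_{\sigma=0}$ converges to some $F_*$ with
$\|F_*\|_{\mathcal H}\le C$. Let $F(\sigma)=e^{\sigma\cL}F_*$. By \eqref{mode} and
$a/b=O(1/s)$, each eigenfunction coefficient of $F_n(\sigma)-F(\sigma)$ tends to
zero uniformly on $[0,\sigma_n]$. By compactness,
\begin{equation}\label{conv}
\sup_{0\le\sigma\le\sigma_n}\|F_n(\sigma)-F(\sigma)\|\to0 .
\end{equation}
Since $b(s_n+\sigma)/b_n=e^{-\nu\sigma}+o(1)$, this proves \eqref{omlaw}.

Write $F=e^{-\nu\sigma}\psi+F^\perp$. For all $\sigma\ge0$ we have
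$\|F^\perp\|\le\|F_*-\psi\|=\lim\|\omega(s_n)\|$ and
$\|F^\perp\|_{\mathcal H}\le C$. Hence
$\|F^\perp\|_{L^4(D_1)}\le C\|F_*-\psi\|^{1/2}$. The interior estimate for linear
parabolic equations in two space variables, on cylinders of radius
$\sqrt\sigma/2$, gives
\begin{equation}\label{interior}
\bigl|\bar\partial F(0,\sigma)-pe^{-\nu\sigma}\bigr|
\le C\sigma^{-3/4}\|F_*-\psi\|^{1/2}\qquad(0<\sigma\le1).
\end{equation}

{\bf Step 2.} Let $Y_0$, $\widehat Y_0$, $\widetilde Y_0$ be the functions $Y$,
$\widehat Y$, $\widetilde Y$ with $\ell=0$. They are the limits of these functions
in $L^{4/3}$ as $\ell\to0$. The functions $[\phi]/b_n-F$ are bounded in $L^6(D_1)$,
and by \eqref{conv} and \eqref{tail} they tend to zero in $L^2(D_1)$. So they tend
to zero in $L^4(D_1)$, uniformly in $\sigma$. Lemma~\ref{size} now gives, uniformly
for $0\le\sigma\le\sigma_n$,
\[
4\pi\nu\Bigl(a_n(\sigma)-a_n(0)+\kappa\int_0^\sigma a_n\Bigr)
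=-\int\bigl(F(\sigma)-F_*\bigr)Y_0
+\int_0^\sigma\!\!\int F(\widetilde Y_0-\widehat Y_0)+o(1).
\]
On the other hand, $F$ is a smooth solution of $F_\sigma=\cL F$ for $\sigma>0$, and
$\partial(1/\bar\zeta)$ is $\pi$ times the Dirac mass at $0$. Hence
\[
\frac d{d\sigma}\int FY_0=\int F(\widetilde Y_0-\widehat Y_0)
-4\pi\,\bar\partial F(0,\sigma).
\]
Combining the last two identities, we arrive at
\[
\nu\Bigl(a_n(\sigma)-a_n(0)+\kappa\int_0^\sigma a_n\Bigr)
=\int_0^\sigma\bar\partial F(0,\sigma')\,d\sigma'+o(1).
\]
We solve this linear equation, using \eqref{interior} and the definition of
$\alpha_*$:
\[
a_n(\sigma)=e^{-\kappa\sigma}a_n(0)
+\alpha_*\bigl(e^{-\nu\sigma}-e^{-\kappa\sigma}\bigr)
+O\bigl(\|\omega(s_n)\|^{1/2}\bigr)+o(1).
\]
Since $\alpha(s_n+\sigma)=e^{\nu\sigma}a_n(\sigma)+o(1)$, this is \eqref{alaw}. The
proof of Proposition~\ref{laws} is complete.
\end{proof}

\appendix

\section{Two basic estimates}\label{appA}

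The first lemma is a standard form of $\ve$-regularity; compare \cite{St}.

\begin{lemma}\label{reg}
There is $\ve_0\in(0,\frac12)$, depending only on $\Omega$, with the following
property. Let $u$ be a smooth solution of \eqref{P} on $[0,t_0]$, let
$x_0\in\overline\Omega$ and $0<R\le1$, and put
\[
\mathcal P_R=\{(x,t)\in\overline\Omega\times[0,t_0]:
|x-x_0|\le R,\ t\ge t_0-R^2\}.
\]
Assume that $R|\nabla u_0|+R^2|\nabla^2u_0|\le1$ on $\mathcal P_R\cap\{t=0\}$.
Assume also that either
\begin{itemize}
\item[(1)] $|u-\n|\le\ve_0$ on $\mathcal P_R$, or
\item[(2)] $B_R(x_0)\subset\Omega$, and
$\varrho^{-1}\int_{B_\varrho(x)}|\nabla u(t)|^2\le\ve_0$ whenever
$B_\varrho(x)\times\{t\}\subset\mathcal P_R$.
\end{itemize}
Then $|\nabla u(x_0,t_0)|\le2/R$.
\end{lemma}

\begin{proof}
Suppose not, and maximize $(R-\varrho)\max_{\mathcal P_\varrho}|\nabla u|$ over
$0\le\varrho\le R$. This gives a point $(x_1,t_1)$ with
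$L=|\nabla u(x_1,t_1)|>2/R$ such that the backward cylinder of radius $1/L$ at this
point lies in $\mathcal P_R$, and $|\nabla u|\le2L$ on it. Rescale this cylinder to
unit size. The rescaled map solves the heat equation with right-hand side bounded
by $4$. Its boundary values are constant, and its initial values, if present, are
bounded in $C^2$. The parabolic $L^p$ estimates bound the H\"older norm of its
gradient on a smaller cylinder. The gradient has norm one at the center. So the
oscillation and the Dirichlet integral at the final time are bounded below. For
small $\ve_0$ this contradicts both alternatives.
\end{proof}

The second lemma rests on the following theorem of Bernand-Mantel, Muratov and
Simon \cite{BMS}. \emph{There is an absolute constant $C$ such that, for every map
$\tilde v:\R^2\to S^2$ with finite Dirichlet integral and degree one, there are
$Q\in SO(3)$ and a bubble $\Phi$ with}
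\begin{equation}\label{rigid}
\int|\nabla(\tilde v-Q\Phi)|^2\le C\Bigl(\int|\nabla\tilde v|^2-8\pi\Bigr).
\end{equation}

\begin{lemma}\label{dec}
Let $v$ be a profile satisfying \eqref{H1}. Assume that $\ve=(G+M)^{1/2}$ is small
and that $|a|\ge\ve^{3/2}$. Then there are $Q\in SO(3)$ and
$\Phi=\Phi_{\hat a,\hat\xi}$ such that
\begin{gather}
\|v-\n-Q(\Phi-\n)\|_{H^1(D_1)}\le C_0\ve,\notag\\
|\hat\xi-\xi|\le C_0\ve^2|\log\ve|,\qquad
|Q-I|+|\hat a/a-1|\le C_0\ve^{1/4},\notag\\
\Bigl|\int\chi WJ\Bigr|+\Bigl|\int\chi\bar\zeta WJ\Bigr|\le C_0\ve^{1/4}|a| .
\label{moments}
\end{gather}
\end{lemma}

\begin{proof}
The constants in this proof depend only on $\chi$. By the definitions of $G$, $M$
and $\tilde v$,
\[
\|v-\tilde v\|_{H^1(D_1)}+\|\nabla\tilde v\|_{L^2(\C\setminus D_{1/2})}
+\|q(\tilde v)\|_{L^2(\C)}\le C\ve .
\]
Since $\int|\nabla\tilde v|^2-8\pi=\int|q(\tilde v)|^2$, the estimate \eqref{rigid}
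gives $Q$ and $\Phi$ such that $\tilde\phi=\tilde v-\n-Q(\Phi-\n)$ satisfies
$\|\nabla\tilde\phi\|_{L^2}\le C\ve$. Rotations about $\n$ only change the argument
of $\hat a$, so we may assume that $|Q-I|\le C|Q\n-\n|$.

The Dirichlet integral of $\Phi$ outside $D_{1/2}$ is at most $C\ve^2$. By
\eqref{bubble}, this forces $|\hat\xi|<\frac12$ and $\lambda=|\hat a|\le C\ve$.
Hence $|\tilde\phi|\le C\ve$ outside $D_1$, and the Poincar\'e inequality gives
$\|\tilde\phi\|_{H^1(D_2)}\le C\ve$. This proves the first estimate.

The differences $\chi J(v)-J(\tilde v)$ and $\chi vJ(v)-\tilde vJ(\tilde v)$ are
$O(\ve^2)$ in $L^1$. Also $\int J(\tilde v)=4\pi$ and $\int\tilde vJ(\tilde v)=0$.
In particular $\int\chi WJ=O(\ve^2)$. Let $D=\{|\zeta-\hat\xi|<2\}$. Up to errors
$O(\ve^2)$, the three numbers $4\pi(\xi-\hat\xi)$, $4\pi a$ and
$\int\chi\bar\zeta WJ$ are equal to
\[
\frac12\int_D(\zeta-\hat\xi)|\nabla\tilde v|^2,\qquad
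\int_D(\zeta-\hat\xi)[\tilde v_r\times\tilde v_z],\qquad
\int_D\overline{(\zeta-\hat\xi)}\,[\tilde v_r\times\tilde v_z].
\]
Replacing $\nabla\tilde v$ by $Q\nabla\Phi$ changes these integrals by at most
$C\ve(\ve+\lambda|\log\lambda|^{1/2})$. Replacing $Q$ by $I$ then changes the last
two by at most $C\lambda|Q-I|$. For $\Phi$ itself, the three integrals are $0$,
$4\pi\hat a+O(\lambda^3)$ and $0$. This proves the estimate for $\hat\xi$, and
\begin{equation}\label{aa}
|a-\hat a|+\Bigl|\int\chi\bar\zeta WJ\Bigr|\le C\lambda|Q-I|+C\ve^2|\log\ve| .
\end{equation}
In particular $\lambda\ge c\ve^{3/2}$.

Let $\mathfrak m$ be the probability measure with density $|\nabla\Phi|^2/8\pi$. This
density has $L^{3/2}$ norm $C\lambda^{-2/3}$, so
$\int|\tilde\phi|^2d\mathfrak m\le C\ve^2\lambda^{-2/3}\le C\ve$. Since
$\int\Phi\,d\mathfrak m=0$ and $|\tilde v|=1$,
\[
\bigl(1+|\n-Q\n|^2\bigr)^{1/2}=\|\tilde v-\tilde\phi\|_{L^2(\mathfrak m)}
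\le1+C\ve^{1/2}.
\]
Thus $|Q-I|\le C\ve^{1/4}$, and \eqref{aa} gives the remaining estimates.
\end{proof}

\section{Estimates for the initial data}\label{appB}

\begin{lemma}\label{initial}
Fix a small $\delta>0$. For large $s_*$, the data \eqref{data} define a continuous
family in $\mathcal X_k$, with $\deg\tilde v=1$ and $G+M\le C_0\beta^2$, where $C_0$
is independent of $\delta$. As $s_*\to\infty$, uniformly in $|\mathbf t|\le2$, we
have
\[
b/\beta\to1,\qquad Z^i-t^i\to0\quad(1\le i\le5),\qquad
\|U(\cdot,s_0)-\n\|_{C^2(\{|\zeta|\ge1/8\})}\to0 .
\]
\end{lemma}

\begin{proof}
The profile of \eqref{data} is $v=\cS(w)$, where on $D_1$
\[
w=\frac{a_0}{\zeta-\xi_0}+f,\qquad
a_0=\frac{\beta(\alpha_*+\delta t^2)}{\Lambda s_*},\qquad
\|f\|_{C^1(D_1)}\le C_0\beta .
\]
The map is smooth at the pole because $1/w$ is smooth there, and the single simple
pole gives degree one. It is smooth on the axis because $e^{ik\vartheta}$ times an
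eigenfunction is a polynomial in $y$. For $|\zeta|\ge\frac18$, the function
$e^{ik\vartheta}w$ and its first two derivatives are bounded by
$C_0\beta(1+|y|)^m$, and they vanish for $|y|\ge s_*$. This gives the $C^2$
estimate. It also shows that $u_0=\n$ outside a ball of radius $s_*\sqrt T$ about
$x_*$.

On $D_1$ we have $|q|\le C|\bar\partial f|\le C_0\beta$ and
\[
|W-2f|\le C\min\Bigl\{1,\frac{|a_0|}{|\zeta-\xi_0|}\Bigr\}+C\beta^3 .
\]
The right-hand side has $L^2$ norm $O(\beta s_*^{-1/2})$, and $1-V$ satisfies the
same bound with $\beta^2$ in place of $\beta^3$. It follows that
$G+M\le C_0\beta^2$, and that
$W/\beta-(\psi+\delta^4t^3+\delta^4t^4)\to0$ in $L^2(\rho)$. This proves the claims
for $b$, $Z^3$, $Z^4$ and $Z^5$.

Let $\Phi=\Phi_{a_0,\xi_0}$. The bound $|D^2\cS|\le C|D\cS|$ gives
$|\nabla v-\nabla\Phi|\le C\beta(1+|\nabla\Phi|)$ on $D_1$. Recall that
$2J=|\nabla v|^2-|q|^2$ and $vJ=v_r\times v_z$. So replacing $v$ by $\Phi$ changes
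$\xi$ and $a$ by at most
\[
C\beta^2+C\beta\int_{D_1}|\zeta|\bigl(|\nabla\Phi|+|\nabla\Phi|^2\bigr)\le C\beta^2 .
\]
Hence $\xi=\xi_0+O(\beta^2)$ and $a=a_0+O(\beta^2)$, which proves the claims for
$Z^1$ and $Z^2$.
\end{proof}

The same bounds give $\int_\Omega|\nabla u_0|^2\le C\sqrt T$. The preimage of $-\n$
under $u_0$ is one round circle. Near it, the stereographic coordinate centered at
$-\n$ equals $e^{-ik\vartheta}(\zeta-\xi_0)/a_0$ to first order. The preimage of a
nearby point therefore winds $k$ times around this circle. So $u_0$, extended by
$\n$ to $\R^3\cup\{\infty\}$, has Hopf invariant $\pm k$.

\end{document}
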